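\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=.9in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bA}{\bar{A}}
\newcommand{\dbar}{\bar{\partial}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\im}{im}
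\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\rank}{rank}

\title[Linearity of resonance varieties]{The Aomoto complex of a geometric lattice and linearity of resonance varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{matroid, geometric lattice, geometric poset, Orlik--Solomon algebra, resonance variety, Leray model, K\"ahler identities}
\subjclass[2020]{Primary 05B35; Secondary 05E14, 14C30, 14N20, 52C35, 55N25}

\begin{document}

\begin{abstract}
We prove that the resonance varieties of any geometric lattice, realizable or not, are unions of rational linear subspaces in every degree and depth. More precisely, in characteristic zero the Betti numbers of the Aomoto complex depend only on which connected flats have weight zero, and even the embedded components of the resonance schemes are cut out by weights of flats. We express these Betti numbers through the poset of flats of negative weight. The proof rests on K\"ahler identities for the Leray model, which also yield a twisted hard Lefschetz theorem and a vanishing theorem for submodular functions. For the Orlik--Solomon algebra of a geometric poset, by contrast, every projective variety over $\Q$ occurs as a linear section of a first resonance variety.
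\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Orlik and Solomon \cite{OS} showed that the cohomology ring of a complex hyperplane arrangement complement can be written down from the intersection lattice alone. Their presentation makes sense for every geometric lattice, so one wants to know which theorems about the cohomology ring are really theorems about the lattice. Bibby and Ramsey \cite{BR} recently carried the construction further, to locally geometric posets, and showed that the no-broken-circuit basis, the Brieskorn decomposition and the deletion-contraction sequence all survive. Properties that come from Hodge theory are harder to free from geometry. One of them, the log-concavity of the Betti numbers, was established for all geometric lattices by Adiprasito, Huh and Katz \cite{AHK}. This paper concerns the basic restriction that geometry places on the \emph{multiplication}.

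Multiplication by an element $\omega_a=\sum a_ie_i$ of degree one turns the Orlik--Solomon algebra into the \emph{Aomoto complex}. The \emph{resonance variety} $\cR^k_m$ is the set of weights $a$ for which its $k$th cohomology has dimension at least $m$. Although it is defined by determinantal equations, Falk \cite{Falk97} conjectured that $\cR^1_1$ is a union of linear subspaces. For lattices realizable over $\C$, linearity was proved in degree one by Cohen and Suciu \cite{CS} and in all degrees by Cohen and Orlik \cite{CO} and Libgober \cite{Lib}. These proofs pass through local systems on the complement and Arapura's theorem \cite{Ara}. Libgober and Yuzvinsky \cite{LY} found an argument that needs no realization, but only in degree one. To our knowledge, linearity in higher degrees has remained open for arbitrary matroids; see Denham's survey \cite{Den} for this question.

We settle it in a stronger form. For any geometric lattice and any field of characteristic zero, \emph{the Betti numbers of the Aomoto complex depend only on the set of connected flats $F$ with $\sum_{i\in F}a_i=0$} (Theorem~\ref{thm:linear}). Every component of every $\cR^k_m$ is therefore defined by equations of this form. The same is true of all associated primes, embedded or not, of the resonance schemes and the Koszul modules (Theorem~\ref{thm:ass}). In degree one, the scheme structure for hyperplane arrangements is the subject of recent work of Aprodu, Farkas, Raicu and Suciu \cite{AFRS}. We also compute the Betti numbers. For real weights they are sums of ``Hodge numbers'' of the poset of flats of negative weight, one of which is a Betti number of its order complex (Theorem~\ref{thm:formula}).

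The proof takes place in the Leray model of Bibby, Denham and Feichtner \cite{BDF}, which is built from the Chow rings of the intervals in the lattice. A real weight splits the twisted differential of this model into operators $\partial$ and $\dbar$, with restriction maps and Gysin maps exchanging roles according to the sign of each flat. We deduce from the Hodge--Riemann relations of \cite{AHK} that $\partial$ and $\dbar$ satisfy the K\"ahler identities (Theorem~\ref{thm:kahler}). Besides linearity, these identities give a Hodge decomposition and hard Lefschetz theorem with twisted coefficients (Theorem~\ref{thm:HL}) and a vanishing theorem of Akizuki--Nakano type (Theorem~\ref{thm:vanish}).

Several ideas are borrowed from geometry. The model for Theorem~\ref{thm:formula} is the degeneration of the Hodge spectral sequence of a unitary local system, from which the realizable case can be extracted (compare \cite{EV,Bud}). Deriving Laplacian identities from a polarized $\mathfrak{sl}_2$-action is a technique of Saito \cite{Sai} and of Guill\'en and Navarro Aznar \cite{GN}, brought to tropical geometry by Amini and Piquerez \cite{AP}. Our local normal form for the Aomoto complex is analogous to that of Green and Lazarsfeld \cite{GL}, and is obtained by the zigzag of Deligne, Griffiths, Morgan and Sullivan \cite{DGMS}.

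Linearity extends to geometric semilattices, but not to the larger class studied in \cite{BR}. Already for geometric posets of rank two, the cone over any projective variety defined over $\Q$ appears as a linear section of $\cR^1_1$ (Theorem~\ref{thm:universal}).

\medskip
\noindent\textbf{Outline.}
Section~\ref{sec:comb} fixes notation for flats and resonance, and attaches a complex of Orlik--Solomon algebras to any set of flats.

Section~\ref{sec:leray} is about the Leray model. We recall it in Section~\ref{sec:model}, compare it with the above complex in Section~\ref{sec:twist}, and prove the K\"ahler identities in Section~\ref{sec:kahler}.

Section~\ref{sec:res} contains the main results. The formula for Betti numbers is in Section~\ref{sec:formula}, linearity in Section~\ref{sec:lattice}, and the Lefschetz and vanishing theorems in Section~\ref{sec:HL}. Geometric posets are treated in Section~\ref{sec:poset}.

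\section{Combinatorial preliminaries}\label{sec:comb}

\subsection{Flats and weights}

Let $\cL$ be a finite geometric lattice of rank $n+1$ with set of atoms $E$, and let $M$ be its simple matroid. We identify the elements of $\cL$ with the flats $F\subseteq E$. A flat is \textbf{proper} if it is neither $\varnothing$ nor $E$, and a \textbf{chain} is a totally ordered, possibly empty, set of proper flats. A nonempty flat $F$ is \textbf{connected} if the restriction $M|F$ is connected. Every flat is the disjoint union of its \textbf{components}, which are connected flats.

For a vector $a=(a_i)_{i\in E}$ and a subset $F\subseteq E$, the \textbf{weight} of $F$ is $a_F:=\sum_{i\in F}a_i$. Put
\[ V:=\{a\in\R^E : a_E=0\},\qquad V_\C:=V\otimes\C. \]

\begin{defn}
For any vector $a$, let $Z(a)$ be the set of connected flats of weight zero. For $a\in V$, let $N(a)$ be the set of flats of negative weight; these are all proper. For a set $Z$ of connected flats, let
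\[ V_Z:=\{a\in V_\C : a_F=0\text{ for all }F\in Z\}. \]
Call $Z$ \textbf{closed} if it contains every connected flat whose weight vanishes identically on $V_Z$. In this case, let $U_Z\subseteq V_\C$ be the open set on which all connected flats outside $Z$ have nonzero weight.
\end{defn}

The set $Z(a)$ is closed for every $a\in V_\C$. For closed $Z$, the stratum $\{a\in V_\C:Z(a)=Z\}$ equals $V_Z\cap U_Z$ and is dense in $V_Z$. Since $V_Z$ is defined over $\Q$, every stratum contains real points.

\subsection{Resonance varieties}

For a loopless matroid $M'$ on $E$, the \textbf{Orlik--Solomon algebra} $A(M')$ is the real exterior algebra on generators $e_i$, $i\in E$, modulo the elements $\sum_j(-1)^je_{i_1}\cdots\widehat{e_{i_j}}\cdots e_{i_k}$ for dependent sets $\{i_1,\dots,i_k\}$. Parallel elements give equal generators, so the algebra depends only on the lattice of flats. Write $\omega_a:=\sum a_ie_i$. The \textbf{reduced} algebra $\bA(M')$ is the subalgebra generated by the $\omega_a$ with $a\in V$. We use the standard decompositions (see \cite{Yuz})
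\begin{equation}\label{eq:OS}
A(M'\oplus M'')=A(M')\otimes A(M''),\qquad A(M')=\bA(M')\otimes{\textstyle\bigwedge}(e_i)\quad\text{for any }i.
\end{equation}
We abbreviate $A(\cL):=A(M)$ and $\bA=\bA(\cL):=\bA(M)$.

\begin{defn}
The \textbf{resonance varieties} of a finite-dimensional graded-commutative algebra $A$ are
\[ \cR^k_m(A):=\{\omega\in A^1\otimes\C : \dim H^k(A\otimes\C,\omega)\geq m\}, \]
where $\omega$ acts by left multiplication.
\end{defn}

To describe the scheme structure, let $S$ be the ring of polynomial functions on $V_\C$, and let $b\in V\otimes S$ be the generic weight. Each $b_F$ is then a linear form in $S$. The \textbf{universal Aomoto complex} is
\[ \cA:=(\bA\otimes S,\ \omega_b). \]
The homology modules of its $S$-dual are the \textbf{Koszul modules} of $\bA$.

Let $(\cC,d)$ be a bounded complex of finitely generated free modules over a Noetherian ring. Its \textbf{jump ideal} $J^k_m(\cC)$ is generated by the minors of size $\rank\cC^k-m+1$ of $d^{k-1}\oplus d^k$. It vanishes at exactly those points where the fiber of $\cC$ has $k$th Betti number at least $m$. Thus $J^k_m(\cA)$ defines a scheme structure on $\cR^k_m(\bA)$. Jump ideals commute with base change and depend only on the homotopy type of $\cC$ \cite[\S2]{BW}. A quasi-isomorphism between such complexes is a homotopy equivalence, which we denote by $\simeq$.

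\begin{lemma}\label{lem:sep}
Suppose that $M'=M'|K\oplus M'|(E\setminus K)$, and let $a$ be a vector with entries in a commutative $\R$-algebra $R$ such that $a_K$ is a unit. Then $(A(M')\otimes R,\omega_a)$ is acyclic. If $a_E=0$, so is $(\bA(M')\otimes R,\omega_a)$.
\end{lemma}
\begin{proof}
By \eqref{eq:OS} there is an odd derivation $D$ of $A(M')$ with $De_i=1$ for $i\in K$ and $De_i=0$ otherwise. It preserves $\bA(M')$, and $D\omega_a+\omega_aD=a_K$.
\end{proof}

\subsection{The complex of a set of flats}

Given a chain $\sigma=\{F_1\subset\dots\subset F_l\}$, put $F_0=\varnothing$ and $F_{l+1}=E$, and let
\[ M_\sigma:=\bigoplus_{j=0}^l\,(M|F_{j+1})/F_j. \]
This is a loopless matroid on $E$. If $\sigma\subseteq\tau$, then every dependent set of $M_\sigma$ is dependent in $M_\tau$, so $\omega_a\mapsto\omega_a$ defines a surjection $\bA(M_\sigma)\to\bA(M_\tau)$.

\begin{defn}
Let $N$ be a set of proper flats. Take variables $c_F$ of degree one for $F\in N$, and write $c_\sigma$ for their product over a chain $\sigma$ in increasing order. Define the graded-commutative algebra
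\[ C(N):=\bigoplus_{\text{chains }\sigma\subseteq N}c_\sigma\,\bA(M_\sigma). \]
Products are formed using the surjections above, and $c_Fc_G=0$ when $F$ and $G$ are incomparable. Give $c_\sigma\bA^p(M_\sigma)$ the bidegree $(p,|\sigma|)$, and set $c:=\sum_{F\in N}c_F$. We define
\[ H^{p,q}(N):=H^{p,q}(C(N),c)\qquad\text{and}\qquad\cC_N:=(C(N)\otimes S,\ c+\omega_b). \]
\end{defn}

The groups $H^{p,q}(N)$ involve no weights, and they form the cohomology of the fiber of $\cC_N$ at the origin. For $p=0$ we obtain the reduced cohomology of the order complex of $N$:
\begin{equation}\label{eq:order}
H^{0,q}(N)=\widetilde H^{q-1}(N;\R).
\end{equation}
For general $p$, the coefficients $\bA^p(M_\sigma)$ are those of tropical cohomology on the Bergman fan \cite{Zha}.

\begin{lemma}\label{lem:local}
Let $\mathfrak p\subseteq S$ be a prime ideal such that every $F\in N$ has a component $K$ with $b_K\notin\mathfrak p$. Then $(\cC_N)_{\mathfrak p}\simeq\cA_{\mathfrak p}$.
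\end{lemma}
\begin{proof}
Projection to the summand $\sigma=\varnothing$ is a surjective chain map $\cC_N\to\cA$. Filter its kernel by $|\sigma|$. Up to shift, the graded pieces are sums of complexes $(\bA(M_\sigma)\otimes S,\omega_b)$ with $\sigma\neq\varnothing$. Choose $F\in\sigma$ and a component $K$ of $F$ with $b_K\notin\mathfrak p$. Each summand in the definition of $M_\sigma$ is either a minor of $M|F$ or disjoint from $F$, so $M_\sigma$ splits as a direct sum along $K$. By Lemma~\ref{lem:sep}, the piece is acyclic after localization.
\end{proof}

\section{The Leray model}\label{sec:leray}

\subsection{The model and its local structure}\label{sec:model}

\begin{defn}[Leray model]
Take generators $x_F$ of degree two and $y_F$ of degree one, indexed by the proper flats. For a function $t$ on proper flats, write
\[ \ell_t:=\sum_Ft_Fx_F,\qquad\eta_t:=\sum_Ft_Fy_F. \]
The \textbf{Leray model} $B=B(\cL)$ is the graded-commutative $\R$-algebra on these generators modulo
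\begin{enumerate}
\item[(i)] $x_Fx_G$, $x_Fy_G$ and $y_Fy_G$, whenever $F$ and $G$ are incomparable; and
\item[(ii)] $\ell_a$, whenever $a\in V$.
\end{enumerate}
Its differential is the derivation with $dy_F=x_F$ and $dx_F=0$.
\end{defn}

The part of $B$ involving no $y_F$ is the \textbf{Chow ring} $\CH=\CH(\cL)$. We write $\CH^i$ for its part of polynomial degree $i$, and call $i$ the \textbf{Chow degree}. For a chain $\sigma$, let $\CH_\sigma$ be the quotient of $\CH$ by all $x_G$ such that $\sigma\cup\{G\}$ is not a chain. Sorting the relations by their monomial in the $y_F$ gives
\begin{equation}\label{eq:decomp}
B=\bigoplus_{\text{chains }\sigma}\CH_\sigma\,y_\sigma.
\end{equation}

A function $s$ on the subsets of $E$ with $s(\varnothing)=s(E)=0$ is \textbf{submodular} if $s(I)+s(J)\geq s(I\cap J)+s(I\cup J)$ for all $I$ and $J$. It is \textbf{strictly submodular} if the inequality is strict whenever $I$ and $J$ are incomparable. An example is $s(I)=|I|\cdot|E\setminus I|$. Our arguments rely on the following two theorems.

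\begin{theorem}[{\cite[\S5]{BDF}, for the maximal building set}]\label{thm:BDF}
The assignment $\omega_a\mapsto\eta_a$, for $a\in V$, extends to a quasi-isomorphism of differential graded algebras $(\bA,0)\to(B,d)$.
\end{theorem}

\begin{theorem}[{\cite[Thm 1.4]{AHK}}]\label{thm:AHK}
The ring $\CH$ vanishes above Chow degree $n$, and there is an isomorphism $\deg\colon\CH^n\to\R$ with $\deg(x_\sigma)=1$ for every maximal chain $\sigma$. Let $\ell=\ell_s$ with $s$ strictly submodular, and let $i\leq n/2$. Then
\begin{enumerate}
\item[(HL)] $\ell^{n-2i}\colon\CH^i\to\CH^{n-i}$ is an isomorphism, and
\item[(HR)] the form $(-1)^i\deg(\ell^{n-2i}uv)$ is positive definite on the primitive part $\ker(\ell^{n-2i+1})\subseteq\CH^i$.
\end{enumerate}
\end{theorem}

We need both statements along every chain $\sigma$. Let $B_\sigma=\bigoplus_\tau\CH_{\sigma\cup\tau}y_\tau$ be the quotient of $B$ by all $x_G$ and $y_G$ such that $\sigma\cup\{G\}$ is not a chain. Here $\tau$ runs over the chains for which $\sigma\cup\tau$ is a chain.

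\begin{lemma}\label{lem:star}
Let $\sigma$ be a chain.
\begin{enumerate}
\item The assignment $\omega_a\mapsto\eta_a$ extends to a quasi-isomorphism $\bA(M_\sigma)\to(B_\sigma,d)$.
\item For strictly submodular $s$, the ring $\CH_\sigma$ satisfies {\rm(HL)} and {\rm(HR)} with respect to $\ell_s$, with top degree $n-|\sigma|$ and degree map $u\mapsto\deg(x_\sigma u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\sigma=\{F_1\subset\dots\subset F_l\}$ and $\cL_j=[F_j,F_{j+1}]$. The generators of $B_\sigma$ are indexed by the $F_i$ and by the proper flats of the $\cL_j$. Two of these flats are incomparable only if they lie in the same $\cL_j$, so the relations (i) are those of the algebras $B(\cL_j)$.

Choose $a^1,\dots,a^l\in V$ with $a^i_{F_j}=\delta_{ij}$. Their span is complementary to $V':=\{a\in V:a_F=0\text{ for }F\in\sigma\}$. Replace the generators $y_{F_i}$ and $x_{F_i}$, which occur in no remaining relation (i), by $\eta_{a^i}$ and $\ell_{a^i}$. The relations (ii) for the $a^i$ kill the new even generators. A vector $a\in V'$ gives weights $a_G$ to the atoms $G$ of each $\cL_j$, with sum zero on each $\cL_j$, and every such system of weights arises. Thus the relations (ii) for $V'$ are those of the $B(\cL_j)$. As differential graded algebras,
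\[ B_\sigma\cong{\textstyle\bigwedge}(\eta_{a^1},\dots,\eta_{a^l})\otimes\bigotimes_jB(\cL_j), \]
with zero differential on the first factor. By \eqref{eq:OS}, likewise $\bA(M_\sigma)\cong\bigwedge(\omega_{a^1},\dots,\omega_{a^l})\otimes\bigotimes_j\bA(\cL_j)$. Now (1) follows from Theorem~\ref{thm:BDF}.

The same change of variables gives $\CH_\sigma\cong\bigotimes_j\CH(\cL_j)$. The degree maps agree, since both take the value one on a monomial completing $\sigma$ to a maximal chain. Choose $a\in V$ with $a_F=s(F)$ for $F\in\sigma$. Then $\ell_s=\ell_s-\ell_a$, and $I\mapsto s(I)-a_I$ induces a strictly submodular function on the sets of atoms of each $\cL_j$. So (2) follows from Theorem~\ref{thm:AHK}, because (HL) and (HR) pass to tensor products \cite[\S7]{AHK}.
\end{proof}

\subsection{Twisting by a set of flats}\label{sec:twist}

Let $r_F$ be left multiplication by $y_F$ on $B$. Let $g_F$ be the odd derivation that sends $y_F$ to $x_F$ and all other generators to zero; it preserves the ideal of relations. These are the \textbf{restriction} and \textbf{Gysin} operators. Both are $\CH$-linear of degree one. Writing $\{\ ,\ \}$ for the anticommutator, we have
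\begin{equation}\label{eq:clifford}
\{r_F,r_G\}=0,\qquad\{g_F,g_G\}=0,\qquad\{r_F,g_G\}=\delta_{FG}\,x_F.
\end{equation}

\begin{defn}
For a set $N$ of proper flats and a weight $a$ with $a_E=0$, put
\[ \delta_N:=\sum_{F\notin N}g_F+\sum_{F\in N}r_F,\qquad\theta_N(a):=\sum_{F\notin N}a_Fr_F+\sum_{F\in N}a_Fg_F. \]
The \textbf{$N$-bigrading} of $B$ places $x_F$ in bidegree $(1,1)$. It places $y_F$ in bidegree $(1,0)$ if $F\notin N$, and in bidegree $(0,1)$ if $F\in N$.
\end{defn}

Then $\delta_N$ has bidegree $(0,1)$ and $\theta_N(a)$ has bidegree $(1,0)$. By \eqref{eq:clifford},
\begin{equation}\label{eq:double}
\delta_N^2=0,\qquad\{\theta_N(a),\theta_N(a')\}=0,\qquad\{\delta_N,\theta_N(a)\}=\ell_a=0.
\end{equation}
We therefore have a complex $\cK_N:=(B\otimes S,\ \delta_N+\theta_N(b))$.

If $u$ has bidegree $(p,q)$ and $f\in S$ is homogeneous, give $u\otimes f$ the internal degree $\deg f-p$. This makes both $\cK_N$ and $\cC_N$ complexes of graded $S$-modules. In particular, their jump ideals are homogeneous.

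\begin{prop}\label{prop:compare}
For every set $N$ of proper flats, $\cK_N\simeq\cC_N$ and $H^{p,q}(B,\delta_N)\cong H^{p,q}(N)$.
\end{prop}
\begin{proof}
Let $T$ be the algebra obtained from $B$ by adjoining the variables $c_F$, $F\in N$, and requiring that the product of any two generators indexed by incomparable flats be zero. Thus $T=\bigoplus_{\sigma\subseteq N}c_\sigma B_\sigma$. Give $x_F$, $y_F$ and $c_F$ the bidegrees $(1,1)$, $(1,0)$ and $(0,1)$. Extend $d$ by $dc_F=0$, and set $\cT:=(T\otimes S,\ d+c+\eta_b)$. We define $S$-algebra maps
\[ \cC_N\xrightarrow{\ \phi\ }\cT\xleftarrow{\ \psi\ }\cK_N. \]
The map $\phi$ is given by $c_F\mapsto c_F$ and $\omega_a\mapsto\eta_a$, and is clearly a chain map. The map $\psi$ sends $y_F$ to $c_F+b_Fy_F$ for $F\in N$ and fixes the other generators.

To see that $\psi$ is a chain map, write the differential of $\cK_N$ as the sum of the derivation $\sum_{F\notin N}g_F+\sum_{F\in N}b_Fg_F$ and multiplication by $\sum_{F\notin N}b_Fy_F+\sum_{F\in N}y_F$. On generators, $\psi$ intertwines this derivation with $d$, and it sends this element to $c+\eta_b$.

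Both maps preserve internal degrees. By the graded Nakayama lemma, applied to their mapping cones, it suffices to show that they are quasi-isomorphisms at $b=0$. There they preserve bidegrees, so this also proves the second assertion. For $\phi$, filter by $|\sigma|$ and apply Lemma~\ref{lem:star}(1).

For $\psi$, write $T=\bigoplus\CH_{\sigma\cup\tau}c_\sigma y_\tau$ and filter $(T,d+c)$ by $|\tau\cap N|$, which the differential does not increase. At $b=0$, the map $\psi$ identifies $(B,\delta_N)$ with the subcomplex on which $\tau\cap N=\varnothing$. The other graded pieces have differential $c+\sum_{F\notin N}g_F$, and they split according to the nonempty set $\rho=\tau\cap N$. Fix $G\in\rho$. On the corresponding summand, the ring $\CH_{\sigma\cup\tau}$ does not depend on whether $G\in\sigma$. Hence the operator $\partial/\partial c_G$ is well defined there, and it is a contracting homotopy.
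\end{proof}

\subsection{The K\"ahler identities}\label{sec:kahler}

Fix $\ell=\ell_s$ with $s$ strictly submodular. Let $h$ act on the degree-$k$ part of $B$ as $k-n$, so that it acts on $\CH^i_\sigma y_\sigma$ as $2i-(n-|\sigma|)$. By Lemma~\ref{lem:star}(2) there is a unique operator $\Lambda$ that preserves the summands of \eqref{eq:decomp}, lowers the Chow degree by one, and satisfies $[\ell,\Lambda]=h$. Thus $\ell$, $h$ and $\Lambda$ define an action of $\mathfrak{sl}_2$ on $B$. Let $w=e^{\ell}e^{-\Lambda}e^{\ell}$ be the Weyl element. If $v$ is primitive with $hv=-kv$, then
\begin{equation}\label{eq:weyl}
w(\ell^jv)=(-1)^j\frac{j!}{(k-j)!}\,\ell^{k-j}v\qquad(0\leq j\leq k).
\end{equation}

Define a symmetric bilinear form on $B$ by making the summands of \eqref{eq:decomp} orthogonal and setting $(uy_\sigma,vy_\sigma):=\deg(x_\sigma uv)$. Here $\deg$ is zero outside Chow degree $n$. For $u,v\in B$ with $v$ of Chow degree $j$, set
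\[ \langle u,v\rangle:=(-1)^j(u,wv). \]

\begin{lemma}\label{lem:adjoint}
The form $\langle\ ,\ \rangle$ is symmetric and positive definite. With respect to it,
\[ r_F^*=[\Lambda,g_F]\qquad\text{and}\qquad g_F^*=-[\Lambda,r_F]. \]
\end{lemma}
\begin{proof}
Let $u,v\in\CH_\sigma$ be primitive, of Chow degrees $i'$ and $i$, and put $k=n-|\sigma|-2i$. By \eqref{eq:weyl},
\[ \langle\ell^{j'}uy_\sigma,\ \ell^jvy_\sigma\rangle=(-1)^i\frac{j!}{(k-j)!}\deg(x_\sigma\ell^{k-j+j'}uv). \]
This vanishes for degree reasons unless $i'+j'=i+j$, and then it vanishes by primitivity unless $i'=i$. The first claim now follows from the Lefschetz decomposition and (HR).

Next, suppose $y_Fy_\sigma=\varepsilon y_{\sigma\cup\{F\}}$ with $\varepsilon=\pm1$. Then $r_F(uy_\sigma)=\varepsilon uy_{\sigma\cup\{F\}}$ and $g_F(vy_{\sigma\cup\{F\}})=\varepsilon x_Fvy_\sigma$. So $r_F$ and $g_F$ are adjoint with respect to $(\ ,\ )$.

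Let $X$ be either of these operators. We have $[\ell,X]=0$ and $[h,X]=X$, so $X$ is a highest weight vector of weight one in $\operatorname{End}(B)$. Applying \eqref{eq:weyl} with $k=1$ to the representation it generates gives $w^{-1}Xw=[\Lambda,X]$. For $u,v\in B$ with $v$ of Chow degree $j$, we obtain
\begin{align*}
\langle r_Fu,v\rangle&=(-1)^j(u,g_Fwv)=(-1)^j(u,w[\Lambda,g_F]v),\\
\langle g_Fu,v\rangle&=(-1)^j(u,r_Fwv)=(-1)^j(u,w[\Lambda,r_F]v).
\end{align*}
The operator $[\Lambda,g_F]$ preserves the Chow degree, while $[\Lambda,r_F]$ lowers it by one. This gives the stated signs.
\end{proof}

Now let $t$ be any real function on the proper flats. Put $\kappa_F=|t_F|^{1/2}$, and define
\[ \partial:=\sum_{t_F>0}\kappa_Fr_F-\sum_{t_F<0}\kappa_Fg_F,\qquad\dbar:=\sum_{t_F>0}\kappa_Fg_F+\sum_{t_F<0}\kappa_Fr_F. \]
By \eqref{eq:clifford}, we have $\partial^2=\dbar^2=0$ and $\{\partial,\dbar\}=\ell_t$. Write $\square_\partial=\{\partial,\partial^*\}$ and $\square_{\dbar}=\{\dbar,\dbar^*\}$.

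\begin{theorem}[K\"ahler identities]\label{thm:kahler}
For every real function $t$ on the proper flats,
\[ \partial^*=[\Lambda,\dbar],\qquad\dbar^*=-[\Lambda,\partial],\qquad\{\partial,\dbar^*\}=0,\qquad\square_\partial-\square_{\dbar}=[\Lambda,\ell_t]. \]
In particular, $\square_\partial=\square_{\dbar}$ when $t_F=a_F$ for some $a\in V$.
\end{theorem}
\begin{proof}
The first two identities follow term by term from Lemma~\ref{lem:adjoint}. The third holds because $\{\partial,[\Lambda,\partial]\}=[\Lambda,\partial^2]=0$. For the last,
\[ [\Lambda,\ell_t]=[\Lambda,\{\partial,\dbar\}]=\{[\Lambda,\partial],\dbar\}+\{\partial,[\Lambda,\dbar]\}=-\square_{\dbar}+\square_\partial.\qedhere \]
\end{proof}

To pass between these operators and those of Section~\ref{sec:twist}, we rescale. For nonzero real numbers $\lambda_F$, the substitution $y_F\mapsto\lambda_Fy_F$ is a $\CH$-linear automorphism of $B$. Conjugation by it sends
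\begin{equation}\label{eq:rescale}
r_F\mapsto\lambda_Fr_F,\qquad g_F\mapsto\lambda_F^{-1}g_F.
\end{equation}

\begin{prop}[$\partial\dbar$-lemma]\label{prop:ddbar}
Let $a\in V$ and $N=N(a)$. Then the complex $(\im\theta_N(a),\delta_N)$ is acyclic.
\end{prop}
\begin{proof}
Take $t_F=a_F$. Apply \eqref{eq:rescale} with $\lambda_F$ equal to $\kappa_F^{-1}$, $\kappa_F$ or $1$ according as $a_F$ is positive, negative or zero. This carries $\theta_N(a)$ to $\partial$ and $\delta_N$ to $\dbar+\gamma$, where $\gamma=\sum_{a_F=0}g_F$.

Grade $B$ by the number of flats of weight zero in the chain $\sigma$. Both $\partial$ and $\dbar$ preserve this grading, and $\gamma$ lowers it by one. Using the resulting finite filtration of $\im\partial$, it suffices to show that $(\im\partial,\dbar)$ is acyclic.

The operators $\dbar$ and $\dbar^*$ anticommute with $\partial$, so they preserve $\im\partial$. Hence $\square_{\dbar}$ is a null-homotopic endomorphism of $(\im\partial,\dbar)$. By Theorem~\ref{thm:kahler}, its restriction to $\im\partial$ equals $\partial\partial^*$. This restriction is invertible because the inner product is positive definite. A complex with a null-homotopic automorphism is acyclic.
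\end{proof}

\section{Resonance varieties and their components}\label{sec:res}

\subsection{Cohomology for real weights}\label{sec:formula}

Let $\cO$ be the local ring of $S$ at the origin. For $a\in V_\C$, let $\tau_a$ be the automorphism $f(b)\mapsto f(b+a)$ of $S$, and let $\tau_a^*$ denote base change along it. The next theorem says that $\cC_N$ looks the same near $a$ as it does near the origin.

\begin{theorem}[Local normal form]\label{thm:translate}
Let $a\in V$ and $N=N(a)$. Then $(\tau_a^*\cC_N)\otimes_S\cO\simeq\cC_N\otimes_S\cO$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:compare} we may replace $\cC_N$ by $\cK_N$. Put $\theta=\theta_N(a)$ and $D=\delta_N+\theta_N(b)$. The two complexes to be compared are $(B\otimes\cO,D+\theta)$ and $(B\otimes\cO,D)$.

By \eqref{eq:double}, $\theta$ anticommutes with $D$. So both contain $(\ker\theta\otimes\cO,D)$ as a subcomplex. Since $\theta^2=0$, the quotient in both cases is $((B/\ker\theta)\otimes\cO,D)$, a bounded complex of finitely generated free $\cO$-modules. Its fiber at the origin is the complexification of $(B/\ker\theta,\delta_N)$. Up to shift and sign, $\theta$ identifies this with $(\im\theta,\delta_N)$, which is acyclic by Proposition~\ref{prop:ddbar}. By Nakayama's lemma the quotient is acyclic, and both inclusions are quasi-isomorphisms.
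\end{proof}

\begin{theorem}[Betti numbers of the Aomoto complex]\label{thm:formula}
For every geometric lattice, every $a\in V$ and every $k$,
\[ \dim H^k(\bA,\omega_a)=\sum_{p+q=k}\dim H^{p,q}(N(a)). \]
In particular, $\dim H^k(\bA,\omega_a)\geq\dim\widetilde H^{k-1}(N(a);\R)$.
\end{theorem}
\begin{proof}
Let $N=N(a)$. Each $F\in N$ has a component of nonzero weight, so by Lemma~\ref{lem:local} the fibers of $\cA$ and $\cC_N$ at $a$ have the same cohomology. By Theorem~\ref{thm:translate}, so do the fibers of $\cC_N$ at $a$ and at the origin. The inequality follows from \eqref{eq:order}.
\end{proof}

\begin{example}
Let $M$ be the graphic matroid of $K_4$. Give the edges of the three perfect matchings the weights $-1$, $-1$ and $2$, respectively, so that each triangle has weight zero. The poset $N(a)$ consists of four edges and two matchings. Its order complex has two components, so $\dim H^{0,1}=1$. A weight in $H^{1,0}$ vanishes on the four negative edges and on all flats of rank two containing one of them, and is therefore zero. Thus $\dim H^1(\bA,\omega_a)=1$. This is the familiar nonlocal resonance of the braid arrangement.
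\end{example}

\begin{example}
Let $\cL$ be the lattice of subspaces of $\mathbb F_q^{n+1}$, which has no complex realization when $n\geq2$. Choose a linear surjection $\pi$ onto $\mathbb F_q^{k+1}$, where $1\leq k\leq n$, and a point $p_0$ of the projectivized target. Let $f$ be the function on its points that has sum zero and equals $-1$ away from $p_0$. Set $a_i=f(\pi(i))$, with $a_i=0$ when $\pi(i)=0$.

A subspace $F$ has negative weight exactly when $\pi(F)$ is nonzero and avoids $p_0$. Taking images and preimages under $\pi$ shows that $N(a)$ is homotopy equivalent to the poset of nonzero subspaces avoiding $p_0$. That poset is shellable \cite{WW}, and is homotopy equivalent to a wedge of $\prod_{j=1}^k(q^j-1)$ spheres of dimension $k-1$. Hence $\dim H^k(\bA,\omega_a)\geq\prod_{j=1}^k(q^j-1)$.
\end{example}

\subsection{Resonance in the lattice case}\label{sec:lattice}

We now pass from real weights to arbitrary ones. Let $Z$ be a closed set of connected flats. Choose a real point $a$ of $V_Z$ such that, for every flat $F$, the weight $a_F$ is zero only if it vanishes on all of $V_Z$. Put $N=N(a)$. This choice has two properties.
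\begin{enumerate}
\item[(P1)] We have $N(a')=N$ for all $a'$ in some open neighborhood $\Omega$ of $a$ in $V_Z\cap V$.
\item[(P2)] Every $F\in N$ has a component outside $Z$, since $a_F\neq0$. By Lemma~\ref{lem:local}, $(\cC_N)_{\mathfrak p}\simeq\cA_{\mathfrak p}$ for every prime $\mathfrak p$ that contains no $b_K$ with $K$ a connected flat outside $Z$.
\end{enumerate}

\begin{prop}[Local equations]\label{prop:equations}
Let $Z$ be closed. On the open set $U_Z$, each ideal $J^k_m(\cA)$ is generated by homogeneous polynomials in the linear forms $b_F$ with $F\in Z$.
\end{prop}
\begin{proof}
By (P2), it suffices to show that the homogeneous ideal $J=J^k_m(\cC_N)$ is generated by such polynomials. For $a'\in\Omega$, Theorem~\ref{thm:translate} gives $\tau_{a'}(J)\cO=J\cO$. Since $J$ is homogeneous, $J\cO\cap S=J$. Hence $\tau_{a'}(J)\subseteq J$.

For fixed $f\in J$, the condition $\tau_{a'}f\in J$ is Zariski closed in $a'$, and $\Omega$ is Zariski dense in $V_Z$. Thus $J$ is stable under all translations by $V_Z$, and so under differentiation in these directions.

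Choose linear coordinates $(u,v)$ on $V_\C$, where $u$ is a basis for the span of the $b_F$ with $F\in Z$. If $f=\sum_\alpha f_\alpha(u)v^\alpha$ lies in $J$, then differentiating in $v$ shows, by descending induction on $|\alpha|$, that every $f_\alpha$ lies in $J$. So do the homogeneous components of the $f_\alpha$, and these generate $J$.
\end{proof}

\begin{theorem}[Linearity of resonance]\label{thm:linear}
Let $\cL$ be any geometric lattice, and let $a,a'\in V_\C$ satisfy $Z(a)=Z(a')$. Then
\[ \dim H^k(\bA\otimes\C,\omega_a)=\dim H^k(\bA\otimes\C,\omega_{a'})\qquad\text{for all }k. \]
Consequently, every irreducible component of every $\cR^k_m(\bA)$ is one of the rational linear subspaces $V_Z$. The equality of dimensions holds over any field of characteristic zero.
\end{theorem}
\begin{proof}
Let $Z=Z(a)$. The generators in Proposition~\ref{prop:equations} are constant on $V_Z$. So the stratum $V_Z\cap U_Z$ is either contained in $\cR^k_m(\bA)$ or disjoint from it, for all $k$ and $m$. This is the first claim. It shows that the closed set $\cR^k_m(\bA)$ is a finite union of strata, and hence the union of their closures $V_Z$. Finally, $\bA$ is defined over $\Q$. Over another field of characteristic zero, the coordinates of $a$ and $a'$ generate a subfield that embeds in $\C$.
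\end{proof}

Since every stratum has a real point, Theorems~\ref{thm:formula} and~\ref{thm:linear} together compute the Betti numbers of the Aomoto complex for all weights.

\begin{corollary}\label{cor:semi}
For a geometric lattice $\cL$ and $a\in\C^E$, the Betti numbers of $(A(\cL)\otimes\C,\omega_a)$ depend only on $Z(a)$. For a geometric semilattice $\cP$, all resonance varieties of its Orlik--Solomon algebra $A(\cP)$ are finite unions of rational linear subspaces.
\end{corollary}
\begin{proof}
If some component of $E$ has nonzero weight, the complex is acyclic by Lemma~\ref{lem:sep}. Otherwise $a\in V_\C$, and by \eqref{eq:OS} the complex is the direct sum of $(\bA\otimes\C,\omega_a)$ and its shift.

A geometric semilattice has the form $\cP=\cL\setminus\cL_{\geq i}$ for an atom $i$ of a geometric lattice $\cL$ \cite{WW}. Then $A(\cP)=A(\cL)/(e_i)\cong\bA(\cL)$ over $\Q$, and Theorem~\ref{thm:linear} applies.
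\end{proof}

The local normal form also controls the components that are invisible set-theoretically.

\begin{theorem}[Associated primes]\label{thm:ass}
Let $W$ be one of the $S$-modules $S/J^k_m(\cA)$ or $H^k(\cA)$, or a Koszul module of $\bA$. Then every associated prime of $W$ is the ideal of a subspace $V_Z$.
\end{theorem}
\begin{proof}
Let $\mathfrak p\in\Ass W$, and let $Z$ be the set of connected flats $F$ with $b_F\in\mathfrak p$. This set is closed, and the zero set of $\mathfrak p$ lies in $V_Z$. Choose $N$ and $\Omega$ as above, and let $W'$ be the module obtained from $\cC_N$ in the same way that $W$ is obtained from $\cA$. By (P2), $\mathfrak p\in\Ass W'$.

The module $W'$ is graded, so all of its associated primes lie in the maximal ideal of the origin. For $a'\in\Omega$, Theorem~\ref{thm:translate} gives $W'\otimes\cO\cong(\tau_{a'}^*W')\otimes\cO$. Hence $\Ass W'\subseteq\tau_{a'}(\Ass W')$, and so $\tau_{a'}$ permutes the finite set $\Ass W'$.

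The open set $\Omega$ generates the additive group $V_Z\cap V$. This group is divisible, so it acts trivially on any finite set. The zero set of $\mathfrak p$ therefore contains the origin and is stable under translation by $V_Z\cap V$. Being Zariski closed, it is all of $V_Z$.
\end{proof}

\begin{remark}
Characteristic zero is essential. Falk \cite{Falk07} found nonlinear components of $\cR^1_1$ over fields of positive characteristic. In the proof above, positivity enters only through Proposition~\ref{prop:ddbar}.
\end{remark}

\subsection{Lefschetz and vanishing theorems}\label{sec:HL}

We record two more consequences of the K\"ahler identities. For $a\in V$, let $B_a\subseteq B$ be the sum of those $\CH_\sigma y_\sigma$ for which $\sigma$ contains no flat of weight zero. It is stable under $d+\eta_a$, and we put
\[ \mathit{IH}^k(a):=H^k(B_a,d+\eta_a). \]
For $a=0$ this is the Chow ring. In general it plays the role of the intersection cohomology of a wonderful compactification with coefficients in a unitary local system.

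\begin{theorem}[Twisted hard Lefschetz]\label{thm:HL}
Let $a\in V$, and let $\ell=\ell_s$ with $s$ strictly submodular. There is a decomposition $\mathit{IH}^k(a)=\bigoplus_{p+q=k}\mathit{IH}^{p,q}(a)$ such that
\[ \ell^{\,n-p-q}\colon\mathit{IH}^{p,q}(a)\to\mathit{IH}^{n-q,n-p}(a) \]
is an isomorphism whenever $p+q\leq n$.
\end{theorem}
\begin{proof}
Take $t_F=a_F$. Rescaling by $\lambda_F=\kappa_F/a_F$ for $a_F\neq0$ carries the differential of $B_a$ to $\partial+\dbar$. The space $B_a$ is stable under $\partial$, $\dbar$, $\ell$ and $\Lambda$. By Theorem~\ref{thm:kahler}, the Laplacian of $\partial+\dbar$ is $2\square_\partial$, so $\mathit{IH}(a)$ is identified with the kernel of $\square_\partial$ on $B_a$. This operator preserves the $N(a)$-bigrading, which gives the decomposition.

Next, $[\ell,\partial^*]=[\ell,[\Lambda,\dbar]]=[h,\dbar]=\dbar$. Thus $[\ell,\square_\partial]=\{\partial,\dbar\}=0$. Since $\square_\partial$ is self-adjoint, its kernel is a direct summand of $B_a$ as a bigraded $\R[\ell]$-module. It therefore inherits the Lefschetz property of Lemma~\ref{lem:star}(2).
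\end{proof}

\begin{theorem}[Vanishing for submodular functions]\label{thm:vanish}
Let $s$ be submodular, and let $N$ be the set of proper flats with $s(F)\geq0$. Then $H^{p,q}(N)=0$ for $p+q<n$. In particular, the reduced real homology of the order complex of $N$ is concentrated in degree $n-1$.
\end{theorem}
\begin{proof}
After adding a small positive multiple of $|I|\cdot|E\setminus I|$, we may assume that $s$ is strictly submodular, positive on $N$, and negative on the other proper flats. Apply Theorem~\ref{thm:kahler} with $\ell=\ell_s$ and $t=-s$. It gives $\square_{\dbar}=\square_\partial-h$, which is positive definite in degrees below $n$. So $(B,\dbar)$ is exact in those degrees. By \eqref{eq:rescale}, $\dbar$ is conjugate to $\delta_N$. Now use Proposition~\ref{prop:compare} and \eqref{eq:order}.
\end{proof}

For generic additive $s$, the statement about the order complex follows from a theorem of Adiprasito and Bj\"orner \cite{AB}, who also determine its homotopy type.

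\subsection{Resonance in the poset case}\label{sec:poset}

We recall the setting of \cite{BR}. A finite ranked poset $\cP$ with a minimum is \textbf{locally geometric} if each $\cP_{\leq x}$ is a geometric lattice. It is \textbf{geometric} if it also has the following property. Whenever a set $I$ of atoms has a minimal upper bound of rank $|I|$, and $x\in\cP$ has smaller rank, some $i\in I$ with $i\not\leq x$ has a common upper bound with $x$.

We need two facts about the Orlik--Solomon algebra $A(\cP)$ \cite[Thms 3.3.2 and 3.4.2]{BR}. Its degree-one part has a basis indexed by the atoms. Moreover, the restriction maps embed $A(\cP)$ as a subalgebra of $\prod_xA(\cP_{\leq x})$, where restriction to $\cP_{\leq x}$ kills the atoms not below $x$.

\begin{theorem}[Universality for geometric posets]\label{thm:universal}
Let $\nu\geq2$, and let $Y\subseteq\C^\nu$ be the zero set of finitely many homogeneous polynomials of positive degree with rational coefficients. There are a geometric poset $\cP$ of rank two and an injective linear map $\alpha\colon\C^\nu\to A^1(\cP)\otimes\C$, defined over $\Q$, such that
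\[ \alpha^{-1}\bigl(\cR^1_1(A(\cP))\bigr)=Y. \]
\end{theorem}
\begin{proof}
We first realize a generic determinantal variety. Fix $p\geq1$ and $q\geq2$. Let the atoms of $\cP$ be the positions $(i,j)$ of a matrix, with $0\leq i\leq p$ and $0\leq j\leq q$. Add one element of rank two above each of the following \emph{blocks} of atoms: each pair in a common column, each row, and the set of all atoms. The poset $\cP$ is locally geometric. It is geometric because any two atoms have a common upper bound.

In the Orlik--Solomon algebra of a lattice of rank two, the derivation $e_i\mapsto1$ is injective in degree two. Hence, for $\omega,\omega'\in A^1(\cP)\otimes\C$, we have $\omega\omega'=0$ if and only if
\begin{equation}\label{eq:block}
\omega_X\cdot\omega'|_X=\omega'_X\cdot\omega|_X\qquad\text{for every block }X.
\end{equation}
Here $\omega_X$ is the sum of the coordinates of $\omega$ over $X$.

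Given a $p\times q$ matrix $\Phi$, let $\omega(\Phi)$ be obtained by adjoining a zeroth row and a zeroth column so that all row and column sums vanish. As a matrix, $\omega(\Phi)$ has kernel $\ker\Phi\oplus\C(1,\dots,1)$. We claim that
\begin{equation}\label{eq:det}
\omega(\Phi)\in\cR^1_1(A(\cP))\iff\ker\Phi\neq0.
\end{equation}

Suppose first that no column of $\omega=\omega(\Phi)$ is zero. For the pairs in column $j$, condition \eqref{eq:block} says that the $j$th column of $\omega'$ is a multiple, say by $t_j$, of the $j$th column of $\omega$. The condition for the block of all atoms then holds automatically. The conditions for the rows say that $(t_0,\dots,t_q)$ lies in the kernel of the matrix $\omega$. Coboundaries correspond to constant vectors, so $H^1(A(\cP)\otimes\C,\omega)\cong\ker\Phi$.

If some column of $\omega(\Phi)$ is zero, then $\ker\Phi\neq0$. The variety $\{\Phi:\ker\Phi\neq0\}$ is irreducible, and since $q\geq2$, its general member gives no zero column. As $\cR^1_1$ is closed, \eqref{eq:det} follows in all cases.

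It remains to write $Y$ as a linear section of this variety. We may assume that the equations of $Y$ all have the same degree $e\geq2$. For $z\in\C^\nu$, consider the following linear equations on a linear functional $v$ on the forms of degree $e-1$ in variables $\xi_1,\dots,\xi_\nu$:
\begin{align*}
z_i\,v(\xi_j\mu)-z_j\,v(\xi_i\mu)&=0&&\text{for $i<j$ and each monomial $\mu$ of degree $e-2$},\\
{\textstyle\sum_i}\,z_i\,v(f_i)&=0&&\text{for each equation $f={\textstyle\sum_i}\,\xi_if_i$ of $Y$}.
\end{align*}
Let $\Phi(z)$ be the matrix of this system, with the $f_i$ chosen rational. It has at least two columns, it is linear in $z$, and each $z_i$ occurs in it up to sign. For $z\neq0$, the solutions of the first group of equations are the multiples of evaluation at $z$. Evaluation at $z$ satisfies the second group exactly when $z\in Y$. Also $0\in Y$ and $\Phi(0)=0$. Thus $\ker\Phi(z)\neq0$ if and only if $z\in Y$, and we may take $\alpha(z)=\omega(\Phi(z))$.
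\end{proof}

\begin{example}
For $p=q=2$, the construction gives a geometric poset with nine atoms whose first resonance variety meets a four-dimensional subspace in the irreducible quadric $\det\Phi=0$. The first resonance variety of a formal finite CW-complex is a union of linear subspaces \cite{DPS}. Hence this algebra $A(\cP)$ is not the cohomology ring of any formal finite complex.
\end{example}

\begin{thebibliography}{DGMS75}

\bibitem[AB14]{AB} K.~Adiprasito and A.~Bj\"orner. Filtered geometric lattices and Lefschetz section theorems over the tropical semiring. arXiv:1401.7301, 2014.

\bibitem[AFRS26]{AFRS} M.~Aprodu, G.~Farkas, C.~Raicu, and A.~I. Suciu. Suciu's conjecture on hyperplane arrangements. arXiv:2610.06683, 2026.

\bibitem[AHK18]{AHK} K.~Adiprasito, J.~Huh, and E.~Katz. Hodge theory for combinatorial geometries. \emph{Ann. of Math.} 188:381--452, 2018.

\bibitem[AP20]{AP} O.~Amini and M.~Piquerez. Hodge theory for tropical varieties. arXiv:2007.07826, 2020.

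\bibitem[Ara97]{Ara} D.~Arapura. Geometry of cohomology support loci for local systems I. \emph{J. Algebraic Geom.} 6:563--597, 1997.

\bibitem[BDF22]{BDF} C.~Bibby, G.~Denham, and E.~M. Feichtner. A Leray model for the Orlik--Solomon algebra. \emph{Int. Math. Res. Not.}, no.~24, 2022.

\bibitem[BR26]{BR} C.~Bibby and P.~Ramsey. The Orlik--Solomon algebra of a locally geometric poset and cohomology of complex abelian arrangements. arXiv:2608.23384, 2026.

\bibitem[Bud09]{Bud} N.~Budur. Unitary local systems, multiplier ideals, and polynomial periodicity of Hodge numbers. \emph{Adv. Math.} 221:217--250, 2009.

\bibitem[BW15]{BW} N.~Budur and B.~Wang. Cohomology jump loci of differential graded Lie algebras. \emph{Compos. Math.} 151:1499--1528, 2015.

\bibitem[CO00]{CO} D.~C. Cohen and P.~Orlik. Arrangements and local systems. \emph{Math. Res. Lett.} 7:299--316, 2000.

\bibitem[CS99]{CS} D.~C. Cohen and A.~I. Suciu. Characteristic varieties of arrangements. \emph{Math. Proc. Cambridge Philos. Soc.} 127:33--53, 1999.

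\bibitem[Den16]{Den} G.~Denham. Higher resonance varieties of matroids. In \emph{Configuration Spaces}, Springer INdAM Series 14. Springer, 2016.

\bibitem[DGMS75]{DGMS} P.~Deligne, P.~Griffiths, J.~Morgan, and D.~Sullivan. Real homotopy theory of K\"ahler manifolds. \emph{Invent. Math.} 29:245--274, 1975.

\bibitem[DPS09]{DPS} A.~Dimca, S.~Papadima, and A.~I. Suciu. Topology and geometry of cohomology jump loci. \emph{Duke Math. J.} 148:405--457, 2009.

\bibitem[EV92]{EV} H.~Esnault and E.~Viehweg. \emph{Lectures on Vanishing Theorems}. DMV Seminar 20. Birkh\"auser, 1992.

\bibitem[Fal97]{Falk97} M.~Falk. Arrangements and cohomology. \emph{Ann. Comb.} 1:135--157, 1997.

\bibitem[Fal07]{Falk07} M.~Falk. Resonance varieties over fields of positive characteristic. \emph{Int. Math. Res. Not.}, no.~3, 2007.

\bibitem[GL91]{GL} M.~Green and R.~Lazarsfeld. Higher obstructions to deforming cohomology groups of line bundles. \emph{J. Amer. Math. Soc.} 4:87--103, 1991.

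\bibitem[GNA90]{GN} F.~Guill\'en and V.~Navarro Aznar. Sur le th\'eor\`eme local des cycles invariants. \emph{Duke Math. J.} 61:133--155, 1990.

\bibitem[Lib02]{Lib} A.~Libgober. First order deformations for rank one local systems with a non-vanishing cohomology. \emph{Topology Appl.} 118:159--168, 2002.

\bibitem[LY00]{LY} A.~Libgober and S.~Yuzvinsky. Cohomology of the Orlik--Solomon algebras and local systems. \emph{Compositio Math.} 121:337--361, 2000.

\bibitem[OS80]{OS} P.~Orlik and L.~Solomon. Combinatorics and topology of complements of hyperplanes. \emph{Invent. Math.} 56:167--189, 1980.

\bibitem[Sai88]{Sai} M.~Saito. Modules de Hodge polarisables. \emph{Publ. Res. Inst. Math. Sci.} 24:849--995, 1988.

\bibitem[WW86]{WW} M.~L. Wachs and J.~W. Walker. On geometric semilattices. \emph{Order} 2:367--385, 1986.

\bibitem[Yuz01]{Yuz} S.~Yuzvinsky. Orlik--Solomon algebras in algebra and topology. \emph{Russian Math. Surveys} 56:293--364, 2001.

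\bibitem[Zha13]{Zha} I.~Zharkov. The Orlik--Solomon algebra and the Bergman fan of a matroid. \emph{J. G\"okova Geom. Topol.} 7:25--31, 2013.

\end{thebibliography}
\end{document}
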